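\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\x}{\mathbf x}
\newcommand{\Dad}{D^b_{\mathrm{adm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
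\DeclareMathOperator{\fmod}{mod}

\title{Localization for Periplectic Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Beilinson--Bernstein type theorem for the periplectic Lie superalgebra $\mf p(n)$, in which the eigenvalues of the Casimir-like element replace the missing central character. The enveloping algebra of $\mf p(n)$ is Koszul dual to the ring of logarithmic differential operators on symmetric matrices, and the Casimir-like element becomes the residue along the discriminant. Admissible complexes whose eigenvalues lie in a strip of width two are equivalent to admissible complexes of $D$-modules on $GL_n/O_n$. In particular, the derived category of Harish-Chandra modules of $GL(n,\R)$ with trivial infinitesimal character is a full subcategory of the derived category $\mc O$ of $\mf p(n)$. A bijection of simple objects and a comparison theorem for extension groups are also obtained.
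\end{abstract}

\maketitle

\let\thefootnote\relax\footnotetext{{\em Key words:} Periplectic Lie superalgebra, localization, Casimir-like element, logarithmic differential operators, Koszul duality, Harish-Chandra modules.}

\section{Introduction}

\subsection{}
The localization theorem of Beilinson and Bernstein \cite{BB} starts by fixing a central character of a reductive Lie algebra, and identifies the resulting modules with $D$-modules. Penkov \cite{Pe} obtained a version for generic representations of classical Lie superalgebras. For the periplectic Lie superalgebra $\mf p(n)$ even the first step is unavailable, since the center of its enveloping algebra consists of scalars (cf.~\cite{Go}). Other methods have been used to treat typical modules \cite{Se, CP2}, finite-dimensional modules \cite{B+9, Ne} and the blocks of category $\mc O$ \cite{CC}. To our knowledge, no localization theorem for atypical $\mf p(n)$-modules has appeared.

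\subsection{}
A substitute for the Casimir element was studied by Chen and Peng \cite{CP1} and by Balagovic et al.\ \cite{B+9}. It is a natural endomorphism $y$ of $M\otimes V$, where $M$ is any $\mf p(n)$-module and $V=\C^{n|n}$. It gives the action of the first polynomial generator of the affine periplectic Brauer algebra, and its generalized eigenspaces are the translation functors. We write $\Sigma(M)$ for its spectrum. One may ask whether $\Sigma(M)$ can do the work of a central character, that is, whether it controls extensions and cuts out categories of $D$-modules.

\subsection{}
We show that it does both. Let $Y$ be the space of symmetric $n\times n$ matrices, and let $\D$ be the ring of differential operators on $Y$ which are logarithmic along the discriminant. We first prove that the bounded derived categories of finitely generated graded modules over $U(\mf p(n))$ and over $\D$ are equivalent (Theorem~\ref{thm:koszul}). Under this equivalence $y$ becomes the residue along the discriminant (Theorem~\ref{thm:residue}).

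Restriction to the nondegenerate matrices then gives a functor $\Loc$ to complexes of ordinary $D$-modules on $GL_n/O_n$. Call a module admissible if it is finitely generated and locally finite over the center of $U(\mf{gl}(n))$; every simple $\mf p(n)$-module has these properties. For admissible $M$ and $M'$ we prove that
\[
\Ext^\bullet_{\mf p(n)}(M,M')\cong\Ext^\bullet_{D(GL_n/O_n)}(\Loc M,\Loc M')
\]
whenever $\Sigma(M)-\Sigma(M')$ contains no integer $\geq2$ (Theorem~\ref{thm:compare}). Our main result, Theorem~\ref{thm:loc}, says that for each $c\in\R$ there is an equivalence
\[
\left\{\begin{array}{c}\text{admissible complexes of $\mf p(n)$-modules}\\ \text{with $c-2<\re a\leq c$ for all $a\in\Sigma$}\end{array}\right\}
\ \simeq\
\left\{\begin{array}{c}\text{admissible complexes of}\\ \text{$D$-modules on $GL_n/O_n$}\end{array}\right\}.
\]

All of this holds equivariantly for a Borel subgroup of $GL_n$ and for $O_n$. The first case identifies the derived category of Harish-Chandra modules of $GL(n,\R)$ with trivial infinitesimal character with the part of $D^b(\mc O)$ on which $y$ has only the eigenvalues $0$ and $-1$ (Theorem~\ref{thm:O}). This part is large: as $n$ varies, its simple modules have all integral simple highest weight modules among their Levi components, up to a twist (Corollary~\ref{cor:universal}). The second case relates Harish-Chandra modules of the real supergroup $P(n,\R)$ to Ginzburg's admissible $D$-modules \cite{Gi}, the character sheaves of $GL_n/O_n$. In both cases we match the simple objects (Theorem~\ref{thm:simples}). The equivalence does not preserve the standard $t$-structures. We determine how they are related, but we do not deduce a closed character formula.

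\subsection{}
Several ideas below come from earlier work. The functor to $\D$-modules refines the Bernstein--Gelfand--Gelfand correspondence \cite{BGG}, and its fibers are the Duflo--Serganova functors \cite{DS}. The closest periplectic precedent is Sam's construction of a $\mf p(n)$-action on the syzygies of symmetric determinantal varieties \cite{Sa}. Our resolution of $\D$ extends to operators of all orders the presentation of logarithmic vector fields contained in J\'ozefiak's complex \cite{Jo}. Logarithmic differential operators were studied in \cite{Ca, Sc}, and we use Schulze's method of extending across the singular locus. The strip condition is modeled on Deligne's canonical extension of a flat connection \cite{De}. Related descriptions of $V$-filtrations in terms of representation theory appear in \cite{BG, LY}.

\subsection{}
Section~\ref{sec:prelim} fixes the module categories and recalls the operator $y$. In Section~\ref{sec:log} we resolve $\D$ by means of $\mf p(n)$, and in Section~\ref{sec:koszul} we deduce the Koszul duality. Residues are the subject of Section~\ref{sec:res}. The comparison and localization theorems are proved in Section~\ref{sec:loc} and applied to simple modules and to category $\mc O$ in Section~\ref{sec:O}. Two calculations are deferred to the appendix.

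\subsection{}
The ground field is $\C$, and $\Z_+=\{0,1,2,\dots\}$. We write $e_{st}$ for the $n\times n$ matrix units. The word \emph{degree} refers to the grading of a module; the position in a complex is always called the \emph{cohomological degree}.

\section{The Lie superalgebra $\mf p(n)$ and its modules}\label{sec:prelim}

\subsection{Basic setting}
Let
\[
\g=\mf p(n)=\left\{\begin{pmatrix}a&u\\ l&-a^t\end{pmatrix}\ \middle|\ u^t=u,\ l^t=-l\right\}=\g_{-1}\oplus\g_0\oplus\g_1,\qquad U=U(\g).
\]
We identify elements of $\g_{-1},\g_0,\g_1$ with the blocks $l,a,u$. Thus $[a,u]=au+ua^t$ and $[u,l]=ul$. Let $E_{st}\in\g_0$ correspond to $e_{st}$, let $z=\sum_sE_{ss}$, and let $Z$ be the center of $U(\g_0)$. The natural module is $V=E\oplus E^*$. Here $E$ has degree $0$ and basis $e_1,\dots,e_n$, while $E^*$ has degree $-1$ and basis $e_{\bar1},\dots,e_{\bar n}$.

Throughout, $K$ is one of the following subgroups of $GL_n$: the trivial group, the upper triangular group $B$, or the orthogonal group $O_n$. Its Lie algebra is $\mf k$.

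We shall use several $\Z$-graded algebras $R$. Each has a homomorphism $U(\g_0)\to R_0$ whose adjoint action integrates to $GL_n$, with $[z,r]=2ir$ for $r\in R_i$. An \emph{$(R,K)$-module} is a graded $R$-module with a compatible rational action of $K$ which preserves degrees and differentiates to the given action of $\mf k$. The finitely generated ones form a category $\fmod(R,K)$. For $R=U$, parity is degree modulo $2$.

\begin{df}
A module $M\in\fmod(R,K)$ is \emph{admissible} if $Z$ acts locally finitely on it and the eigenvalues of $z$ on $M_i$ have real part in $[2i,2i+2)$. The complexes with admissible cohomology form a full subcategory $\Dad(R,K)$ of $D^b(\fmod(R,K))$, and are called admissible.
\end{df}

The second condition only fixes a grading and a parity, since an ungraded $Z$-locally finite module has a unique grading which satisfies it. In particular, each simple $\g$-module is admissible for $K=1$ up to parity, as it is a quotient of a Kac module induced from a simple $\g_0$-module \cite{CM}. The operator $z-2\deg$ is a natural endomorphism of all graded modules. Hence an admissible module has no extensions with a nontrivial degree shift of another one, and $\Ext$ groups between admissible modules equal their ungraded versions.

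\subsection{The Casimir-like element}
Let $\{u_\alpha\}$ be the basis of $\g_1$ formed by the $e_{st}+e_{ts}$ ($s<t$) and the $e_{ss}$. Let $u'_\alpha\in\mf{gl}(V)$ have lower left block $-u_\alpha$ in the first case and $-2u_\alpha$ in the second. Let $\{l_\beta\}$ be the basis $e_{st}-e_{ts}$ ($s<t$) of $\g_{-1}$, and let $l'_\beta$ have upper right block $-l_\beta$. All other blocks of $u'_\alpha$ and $l'_\beta$ are zero. By \cite[Proposition 2.1]{CP1} and \cite{B+9},
\begin{equation}\label{eq:y}
y=\sum_{s,t}E_{st}\otimes\begin{pmatrix}e_{ts}&0\\0&e_{st}\end{pmatrix}+\sum_\alpha u_\alpha\otimes u'_\alpha+\sum_\beta l_\beta\otimes l'_\beta
\end{equation}
is a $\g$-endomorphism of $M\otimes V$ for every $\g$-module $M$. It is the operator $y_1=2C$ of \cite{CP1}.

\begin{df}
The \emph{spectrum} $\Sigma(M)$ of $M\in\Dad(U,K)$ is the set of $a\in\C$ such that $y-a$ is not bijective on $H^\bullet(M)\otimes V$.
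\end{df}

For a $\g_0$-module $W$, define $\g_0$-endomorphisms $\rho_+$ of $W\otimes E$ and $\rho_-$ of $W\otimes E^*$ by
\begin{equation}\label{eq:rho}
\rho_+(v\otimes e_j)=\sum_tE_{jt}v\otimes e_t,\qquad
\rho_-(v\otimes e_{\bar k})=\sum_sE_{sk}v\otimes e_{\bar s}-(n+1)v\otimes e_{\bar k}.
\end{equation}
For $w\in M\otimes V$, let $w_-$ be its component in $M\otimes E^*$. The next lemma is verified in Appendix~\ref{app:y}.

\begin{lemma}\label{lem:y}
Let $M$ be a $\g$-module and $w\in M\otimes V$.
\begin{enumerate}
\item If $w\in M^{\g_1}\otimes E$, then $yw=\rho_+w$.
\item If $w\in(M\otimes V)^{\g_1}$, then $(yw)_-=\rho_-w_-$.
\item If $W\subset M$ is a $\g_0$-submodule and $w\in W\otimes E^*$, then $yw\equiv(\rho_-+2)w$ modulo $\g_{-1}(W\otimes E)$.
\end{enumerate}
\end{lemma}

\subsection{Central characters of the even part}
We record the character of $Z$ on a $\g_0$-module of highest weight $\lambda$ as the multiset $\chi$ with \emph{entries} $\chi_i=\lambda_i-i+1$. A $Z$-locally finite module $W$ is the direct sum of its generalized eigenspaces $W_\chi$.

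\begin{lemma}\label{lem:central}
Let $W=W_\chi$ be a $\g_0$-module.
\begin{enumerate}
\item For a finite-dimensional $GL_n$-module $F$, the module $W\otimes F$ is $Z$-locally finite. Its characters have the form $\chi+\nu$, where $\nu$ is a weight of $F$.
\item On the summand of $W\otimes E$ where $\chi_i$ is replaced by $\chi_i+1$, the operator $\rho_+$ has generalized eigenvalue $\chi_i$. On the summand of $W\otimes E^*$ where $\chi_i$ is replaced by $\chi_i-1$, the operator $\rho_-$ has generalized eigenvalue $\chi_i-2$.
\item If $W\neq0$, and $a$ is an entry of $\chi$ but $a+1$ is not, then $a$ is an eigenvalue of $\rho_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Kostant's theorem \cite{Ko}. The element $\Omega=\sum E_{st}E_{ts}$ takes the value $\sum_i\chi_i(\chi_i+n-1)$ at $\chi$, up to an additive constant. Part (2) therefore follows from
\begin{equation}\label{eq:casimir}
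\rho_+=\tfrac12(\Omega_{W\otimes E}-\Omega_W-n),\qquad
\rho_-=-\tfrac12(\Omega_{W\otimes E^*}-\Omega_W-n)-(n+1).
\end{equation}
For (3), pass to a nonzero cyclic submodule on which $Z$ acts by scalars, so that $\rho_+$ satisfies a polynomial equation. The Perelomov--Popov formula (see \cite[Section 7.1]{Mo}) gives the partial trace of its resolvent:
\[
1+\tr_E(t-\rho_+)^{-1}=\prod_i\frac{t-\chi_i+1}{t-\chi_i}.
\]
The right side has a pole at $t=a$, so $a$ is an eigenvalue of $\rho_+$.
\end{proof}

\section{Logarithmic differential operators}\label{sec:log}

\subsection{The algebra $\D$}
Regard $\g_1$ as an ordinary affine variety $Y$. Let $A=\C[Y]$, let $\x=(x_{st})$ be the generic symmetric matrix, and put $f=\det\x$. We set $\deg x_{st}=-1$. An element $a\in\g_0$ acts on $A$ by the vector field $\xi_a$ with
\begin{equation}\label{eq:xi}
\xi_a(\x)=-(a\x+\x a^t),\qquad \xi_a(f)=-2\tr(a)f.
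\end{equation}

\begin{df}
The ring of \emph{logarithmic differential operators} is
\[
\D=\{P\in D(Y)\mid P(f^kA)\subset f^kA\text{ for all }k\in\Z\}.
\]
\end{df}

It contains $A$ and all $\xi_a$, and $f\D=\D f$. The localization $\D^\circ=\D[f^{-1}]$ is the ring of all differential operators on $Y^\circ=\{f\neq0\}=GL_n/O_n$.

\subsection{A resolution of $\D$}
Let $Q=\sum_\alpha x_\alpha\otimes u_\alpha\in A\otimes\g_1$ be the tautological element, so that $Q^2=0$ in $D(Y)\otimes U$. Let $\B\subset D(Y)\otimes U$ be the subalgebra generated by $A\otimes1$, by $1\otimes\g_{-1}$, and by the elements $\xi_a\otimes1+1\otimes a$, which we denote again by $a$. Applying $\B$ to $1\otimes1\in A\otimes U$ shows that
\[
\B=A\rtimes U(\g_0\oplus\g_{-1}).
\]
The element $Q$ commutes with $A$ and $\g_0$. For $l\in\g_{-1}$, the vector field $\sum(\x l)_{st}\xi_{E_{st}}$ sends $\x$ to $-(\x l\x+\x l^t\x)=0$. Hence
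\begin{equation}\label{eq:d}
[Q,l]=\sum_{s,t}(\x l)_{st}E_{st}\in\B.
\end{equation}
So $[Q,-]$ makes $\B$ a dg algebra, with $\g_{-1}$ in cohomological degree $-1$ and $\B^0=A\rtimes U(\g_0)$. There is a homomorphism of dg algebras $\B\to\D$ with $a\mapsto\xi_a$ and $l\mapsto0$.

Identify $\g_0^*$ with $\g_0$ by the trace form, and consider the scheme
\[
\mc X_K=\{(u,\eta)\in Y\times\mf k^\perp\mid \eta u=u\eta^t\}.
\]
It is cut out by the $\binom n2$ symbols $\tr(\eta ul_\beta)$ of the elements \eqref{eq:d}. The following dimension count is carried out in Appendix~\ref{app:dim}.

\begin{lemma}\label{lem:dim}
\begin{enumerate}
\item $\mc X_K$ has codimension $\binom n2$ in $Y\times\mf k^\perp$.
\item In $\mc X_1$, the locus where $u$ has corank $\geq2$ has codimension at least $2$.
\item For $K=B$ or $O_n$, the locus in $\mc X_K$ where $\eta$ is nilpotent has dimension at most $\dim Y$.
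\end{enumerate}
\end{lemma}

The category of $(\g_0,K)$-modules is generated by finitely generated projectives. For $K=1$ or $O_n$ these are the summands of the modules $P_F=U(\g_0)\otimes_{U(\mf k)}F$, with $F$ a finite-dimensional $K$-module. For $K=B$ they are the projectives of the integral category $\mc O$ of $\g_0$, so they are filtered by Verma modules $P_F$.

\begin{thm}\label{thm:resolution}
\begin{enumerate}
\item The map $\B\to\D$ is a quasi-isomorphism. Thus $\D$ is the quotient of the noetherian ring $A\rtimes U(\g_0)$ by the relations
\begin{equation}\label{eq:rel}
\sum_jx_{jk}E_{jt}=\sum_jx_{jt}E_{jk}\qquad(1\leq k,t\leq n).
\end{equation}
\item For each finitely generated projective $(\g_0,K)$-module $P$, the map $\B\otimes_{U(\g_0)}P\to\D\otimes_{U(\g_0)}P$ is a quasi-isomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
Filter $\B$ by giving $A$ order $0$ and $\g_0\oplus\g_{-1}$ order $1$. The associated graded complex of $\B\otimes_{U(\g_0)}P_F$ is
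\[
A\otimes S(\g_0/\mf k)\otimes\Lambda(\g_{-1})\otimes F,
\]
the Koszul complex of the equations of $\mc X_K$ tensored with $F$. By Lemma~\ref{lem:dim}(1) it is exact in negative cohomological degrees. The same then holds for $\B\otimes_{U(\g_0)}P_F$, and hence for $\B\otimes_{U(\g_0)}P$. The case $K=1$ also gives $\gr H^0(\B)=\C[\mc X_1]$. It remains to prove that $H^0(\B)=\D$.

Let $Y'\subset Y$ be the open set of matrices of corank at most $1$. The divisor $f=0$ is smooth in $Y'$ and is the orbit of $u_0=\diag(1,\dots,1,0)$. Let $T$ be the bundle of logarithmic vector fields on $Y'$. The field $\xi_{E_{nn}}$ vanishes at $u_0$ and sends $f$ to $-2f$, so the $\xi_a$ span $T$. Moreover $l\mapsto ul$ is injective for $u\in Y'$, because a skew matrix of rank at most $1$ is zero. Comparing ranks, we obtain an exact sequence of vector bundles
\[
0\to Y'\times\g_{-1}\to Y'\times\g_0\to T\to0.
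\]
Hence $\mc X_1|_{Y'}$ is the total space of $T^*$.

Along a smooth divisor, logarithmic operators are generated by functions and logarithmic vector fields. So symbols give maps
\[
\C[\mc X_1]=\gr H^0(\B)\to\gr\D\hookrightarrow\Gamma(Y',S(T))=\C[\mc X_1|_{Y'}].
\]
The composite is restriction. It is bijective, since $\mc X_1$ is Cohen--Macaulay and the removed locus has codimension at least $2$. Therefore $H^0(\B)\to\D$ is bijective.
\end{proof}

\section{A Koszul duality functor}\label{sec:koszul}

Regard $U$ as a dg algebra with zero differential and with $\g_i$ in cohomological degree $i$. A complex $(M,d)$ of graded $U$-modules is the same thing as a graded dg $U$-module: place $M^p_i$ in cohomological degree $p+i$ and use the differential $d'=(-1)^id$. Define
\[
\kappa(M)=(A\otimes M,\ d'+Q).
\]
The action of $D(Y)\otimes U$ makes this a dg $\B$-module. For a module $M$, its fiber at $u\in Y$ is the complex $(M,u)$, which computes the Duflo--Serganova functor. Since $A=S(\g_1^*)$, the complex $\kappa(M)$ is a regrading of the Chevalley--Eilenberg complex of $\g_1$:
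\begin{equation}\label{eq:CE}
H^j(\kappa M)_i=H^{j-i}(\g_1,M)_i.
\end{equation}

\begin{thm}\label{thm:koszul}
The functor $\kappa$ induces an equivalence
\[
D^b(\fmod(U,K))\simeq D^b(\fmod(\D,K)),
\]
which restricts to an equivalence $\Dad(U,K)\simeq\Dad(\D,K)$.
\end{thm}

\begin{proof}
For $R=U,\B,\D$, let $\mathbf D(R)$ be the derived category of dg $(R,K)$-modules whose degrees are bounded above. The rings $U$ and $\D$ are noetherian. For them, truncation and passage to finitely generated subcomplexes identify $D^b(\fmod(R,K))$ with the full subcategory of $\mathbf D(R)$ of objects with finitely generated total cohomology.

\smallskip
{\bf Claim 1}: The functor $\kappa:\mathbf D(U)\to\mathbf D(\B)$ is an equivalence.

We have $\kappa=\kappa(U)\otimes_U-$, and its right adjoint is $\Phi=\Hom_\B(\kappa(U),-)$. Both preserve $K$-equivariance, with $K$ acting on $\kappa(U)$ by conjugation. Put $\Lambda=U(\g_1)=\Lambda(\g_1)$. The PBW theorem gives $\kappa(U)=\B\otimes_A(A\otimes\Lambda,Q)$. Hence
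\[
\Phi(N)=\Hom_A(A\otimes\Lambda,N)=\Lambda^*\otimes N
\]
is the Koszul complex of the $A$-module $N$, with the diagonal action of $\g_0$. As maps of complexes, the unit $M\to\Lambda^*\otimes A\otimes M$ and the counit $A\otimes\Lambda^*\otimes N\to N$ involve only the actions of $\Lambda$ and $A$.

Filter $M$ by the dg $\Lambda$-submodules $M_{\geq i}$, and $N$ by the dg $A$-submodules $N_{\leq i}$. The induced filtrations are finite in each degree, because $A$ and $\Lambda^*$ lie in degrees $\leq0$ and $M,N$ are bounded above. It follows that $\kappa$ and $\Phi$ preserve quasi-isomorphisms. On the subquotients, the unit and the counit come from the maps $\C\to\Lambda^*\otimes A\to\C$. These are quasi-isomorphisms, since $\Lambda^*\otimes A$ is the Koszul resolution of $\C$. This proves Claim 1.

\smallskip
{\bf Claim 2}: Restriction $\mathbf D(\D)\to\mathbf D(\B)$ is an equivalence.

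Every object of $\mathbf D(\B)$ has a semi-projective resolution $N'$. This is the union of an increasing chain of dg submodules whose successive quotients are direct sums of shifts of modules $\B\otimes_{U(\g_0)}P$, with $P$ finitely generated and projective. Its degrees can be kept bounded above, as $\B$ lies in degrees $\leq0$. By Theorem~\ref{thm:resolution}(2), the map $N'\to\D\otimes_\B N'$ is a quasi-isomorphism. So the unit of the derived adjunction is invertible. Restriction detects isomorphisms, so the counit is invertible as well.

\smallskip
{\bf Claim 3}: Both $\kappa$ and $\Phi$ preserve finite generation and admissibility of cohomology.

By exact triangles it suffices to treat a single module. If $M\in\fmod(U,K)$, then $M$ is finitely generated over $U(\g_0)$. So $\kappa(M)$ is a bounded complex of finitely generated modules over the noetherian ring $\B^0$. If $N\in\fmod(\D,K)$, then the cohomology of $\Phi(N)$ is $\operatorname{Tor}^A_\bullet(\C,N)$, which has finitely many nonzero terms. Resolve $N$ by free $\B^0$-modules of finite rank. These are free over $A$, and $\C\otimes_A\B^0=U(\g_0)$, so each term is finitely generated over $U(\g_0)$.

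Finally, as $\g_0$-modules, $\kappa(M)$ and $\Phi(N)$ arise by tensoring with rational $GL_n$-modules on which $z=2\deg$. Admissibility follows from Lemma~\ref{lem:central}(1).
\end{proof}

From now on we regard $\kappa(M)$ as an object of $D^b(\fmod(\D,K))$.

\begin{df}
The \emph{localization functor} $\Loc:\Dad(U,K)\to\Dad(\D^\circ,K)$ is given by $\Loc(M)=\kappa(M)[f^{-1}]$.
\end{df}

\section{Residues}\label{sec:res}

\subsection{The Casimir-like element as a residue}
For a $\D$-module $N$, consider the $\g_0$-homomorphism
\[
\x:N\otimes E^*\to N\otimes E,\qquad v\otimes e_{\bar k}\mapsto\sum_jx_{jk}v\otimes e_j.
\]

\begin{lemma}\label{lem:intertwine}
We have $\rho_+\x=\x\rho_-$.
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, $\sum_j[E_{jt},x_{jk}]=-(n+1)x_{tk}$. Hence the coefficients of $e_t$ in $\rho_+\x(v\otimes e_{\bar k})$ and in $\x\rho_-(v\otimes e_{\bar k})$ are
\[
\Big(\sum_jx_{jk}E_{jt}-(n+1)x_{tk}\Big)v\quad\text{and}\quad\Big(\sum_jx_{jt}E_{jk}-(n+1)x_{tk}\Big)v.
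\]
They agree by \eqref{eq:rel}.
\end{proof}

\begin{rem}
Let $N$ be a vector bundle with a flat logarithmic connection. The fiber of the cokernel of $\x$ at $u_0=\diag(1,\dots,1,0)$ is $N_{u_0}\otimes e_n$, and $\rho_+$ acts on it as $E_{nn}$. Since $\xi_{E_{nn}}$ vanishes at $u_0$ and sends $f$ to $-2f$, this is $-2$ times the classical residue. The pair $(\rho_-,\rho_+)$ thus extends the residue to all $\D$-modules and across the singularities of the discriminant.
\end{rem}

If $N$ is $Z$-locally finite, write $(N\otimes E^*)_a$ and $(N\otimes E)_a$ for the generalized $a$-eigenspaces of $\rho_-$ and $\rho_+$, and put
\[
\Sigma(N)=\{a\in\C\mid \x:(N\otimes E^*)_a\to(N\otimes E)_a\text{ is not bijective}\}.
\]

\begin{thm}\label{thm:residue}
Let $M\in\Dad(U,K)$ and $H^j=H^j(\kappa M)$. There is an exact sequence
\[
\cdots\to H^j\otimes E^*\xrightarrow{\ \pm\x\ }H^j\otimes E\to H^j(\kappa(M\otimes V))\to H^{j+1}\otimes E^*\to\cdots
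\]
whose maps intertwine $\rho_-$, $\rho_+$ and $y$. The operator $y$ satisfies a polynomial equation on $H^\bullet(M)\otimes V$, so $\Sigma(M)$ is the finite set of its eigenvalues. Moreover
\[
\Sigma(M)=\bigcup_j\Sigma(H^j).
\]
\end{thm}

\begin{proof}
The sequence $0\to E\to V\to E^*\to0$ of $(\g_0\oplus\g_1)$-modules gives the long exact sequence, naturally in $M$. The connecting map is induced by the action of $Q$ on $V$, which is the matrix $\x$.

To check the intertwining, replace $M$ by the quasi-isomorphic complex $J=\Phi\kappa(M)$. Its terms are injective over $\Lambda$, and so are those of $J\otimes V$. In each degree, $\kappa(J)$ is a double complex with finitely many columns, and its $Q$-cohomology is $J^{\g_1}$. So $J^{\g_1}\to\kappa(J)$ is a quasi-isomorphism, and likewise for $J\otimes V$. The long exact sequence is therefore that of
\[
0\to J^{\g_1}\otimes E\to(J\otimes V)^{\g_1}\to J^{\g_1}\otimes E^*\to0,
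\]
and Lemma~\ref{lem:y}(1),(2) apply.

By Lemma~\ref{lem:central}(2), $y$ now acts locally finitely on the finitely generated $\D$-module $H^\bullet(\kappa(M\otimes V))$. Being $\D$-linear, it is killed there by a nonzero polynomial $p$. An endomorphism of a bounded complex which vanishes on cohomology is nilpotent in the derived category. By Theorem~\ref{thm:koszul}, a power of $p(y)$ kills $H^\bullet(M)\otimes V$.

By the same theorem, $a\notin\Sigma(M)$ if and only if the generalized $a$-eigenspace of $y$ on $H^\bullet(\kappa(M\otimes V))$ is zero. By the exact sequence, this means that $a\notin\Sigma(H^j)$ for all $j$.
\end{proof}

In particular, $\Sigma(N)$ is finite for every admissible $\D$-module $N$.

\subsection{Residues and central characters}
Call $S\subset\C$ a \emph{lower set} if $S-1\subset S$. For a $Z$-locally finite $\D$-module $N$, let $N^S$ be the sum of those $N_\chi$ for which all entries of $\chi$ lie in $S$. The weights of $A$ lie in $-\Z_+^n$. So $N^S$ is a $\D$-submodule, by Lemma~\ref{lem:central}(1) and Theorem~\ref{thm:resolution}(1). The functor $N\mapsto N^S$ is exact. Multiplication by $f$ lowers all entries by $2$, and $N[f^{-1}]$ is again $Z$-locally finite.

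\begin{prop}\label{prop:key}
Let $N$ be a $Z$-locally finite $\D$-module and $S$ a lower set.
\begin{enumerate}
\item If $N$ is finitely generated and $\Sigma(N)\subset S$, then $N=N^S$.
\item If $\Sigma(N)\cap(S-2)=\emptyset$, then $N^S\to N[f^{-1}]^S$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The module $N$ is generated over $A$ by finitely many of the $N_\chi$. So in each coset of $\Z$ the entries occurring in $N$ are bounded above. Let $a$ be the largest entry in its coset. By Lemma~\ref{lem:central}(2),(3), we have $(N\otimes E^*)_a=0$ and $(N\otimes E)_a\neq0$. Thus $a\in\Sigma(N)\subset S$, and so all entries lie in $S$.

(2) Let $T$ be the kernel or the cokernel of $N\to N[f^{-1}]$. We must show that $T^S=0$. For $a\in S-2$, the map $\x$ is bijective on the generalized $a$-eigenspaces for $N$ and for $N[f^{-1}]$. These eigenspaces are exact functors, so the same is true for $T$. All eigenvalues of $\rho_-$ on $T^S\otimes E^*$ lie in $S-2$. Hence $\x$ is injective on $T^S\otimes E^*$.

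Suppose that $T^S\neq0$. Each of its elements is killed by a power of $f$, so $fv=0$ for some nonzero $v\in T^S$. We use McCoy's argument. Let $r$ be maximal such that some $r\times r$ minor of $\x$ does not kill $v$; then $0\leq r<n$. Add one column to this minor. Let $w\in T^S\otimes E^*$ have as coordinates the signed maximal minors of the resulting $r\times(r+1)$ matrix, applied to $v$, and zero elsewhere. Then $w\neq0$. Each coordinate of $\x w$ is zero or, up to sign, an $(r+1)\times(r+1)$ minor applied to $v$. So $\x w=0$, a contradiction.
\end{proof}

\section{A localization theorem for $\mf p(n)$}\label{sec:loc}

\subsection{Comparison of extension groups}
In this subsection, $\Ext$ is taken in the category of all $(R,K)$-modules. For a finitely generated first argument, it can be computed from a resolution by modules $R\otimes_{U(\g_0)}P$ with $P$ finitely generated and projective.

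\begin{lemma}\label{lem:vanish}
Let $S$ be a lower set, and let $N,T$ be $Z$-locally finite $(\D,K)$-modules. Suppose that $N$ is finitely generated, $N=N^S$ and $T^S=0$. Then $\Ext^i_\D(N,T)=0$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $i$, for all $N$ at once; the case $i<0$ is trivial. Choose a finitely generated graded $(\g_0,K)$-submodule $W$ which generates $N$, and a resolution $P_\bullet\to W$ by finitely generated projectives. Put $G=\D\otimes_{U(\g_0)}P_\bullet$. Since $W$ and $T$ have no central character in common,
\[
\Hom(G,T[i])=\Ext^i_{(\g_0,K)}(W,T)=0.
\]
By Theorem~\ref{thm:resolution}(2), $G$ is quasi-isomorphic to $\B\otimes_{U(\g_0)}W=A\otimes\Lambda(\g_{-1})\otimes W$. All weights of $A\otimes\Lambda(\g_{-1})$ lie in $-\Z_+^n$. So $G$ has finitely many nonzero cohomology modules, and each satisfies the hypotheses on $N$.

Complete the natural map to a triangle $G'\to G\to N$. As $H^0(G)\to N$ is onto, $G'$ has cohomology only in cohomological degrees $\leq0$, and these modules again satisfy the hypotheses on $N$. By induction $\Hom(G',T[i-1])=0$. Hence $\Ext^i_\D(N,T)=0$.
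\end{proof}

\begin{thm}\label{thm:compare}
Let $M,M'\in\Dad(U,K)$. Suppose that $a-b\notin\{2,3,4,\dots\}$ for all $a\in\Sigma(M)$ and $b\in\Sigma(M')$. Then
\[
\Loc:\Hom(M,M'[i])\to\Hom(\Loc M,\Loc M'[i])
\]
is an isomorphism for every $i\in\Z$.
\end{thm}

\begin{proof}
By Theorems~\ref{thm:koszul} and~\ref{thm:residue} and the five lemma, it suffices to prove the corresponding statement for admissible $\D$-modules $N,N'$ whose spectra satisfy the same condition. Localizing a projective resolution of $N$ gives
\[
\Ext^i_{\D^\circ}(N[f^{-1}],N'[f^{-1}])=\Ext^i_\D(N,N'[f^{-1}]).
\]
Let $S=\Sigma(N)-\Z_+$. The hypothesis says that $\Sigma(N')\cap(S-2)=\emptyset$. By Proposition~\ref{prop:key}, we have $N=N^S$, and the kernel and the cokernel $T$ of $N'\to N'[f^{-1}]$ both satisfy $T^S=0$. Lemma~\ref{lem:vanish} now gives $\Ext^i_\D(N,N')\cong\Ext^i_\D(N,N'[f^{-1}])$.
\end{proof}

The trivial module has spectrum $\{0\}$ and localizes to $\C[Y^\circ]$. Taking $K=1$, we obtain the following.

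\begin{cor}
If $M$ is an admissible $\mf p(n)$-module and $\Sigma(M)$ contains no integer $\leq-2$, then $H^\bullet(\mf p(n),M)\cong H^\bullet_{\mathrm{dR}}(GL_n/O_n,\Loc M)$.
\end{cor}

\begin{rem}
For trivial coefficients, the cohomology of $\mf p(n)$ goes back to Fuks and Leites \cite{FL}. The number $2$ in Theorem~\ref{thm:compare} cannot be raised. Indeed, the one-dimensional module $\det^{-2}$ has spectrum $\{-2\}$ and localizes to $\C[Y^\circ][n]$. So the conclusion fails for $M=\C$, $M'=\det^{-2}$ and $i=-n$.
\end{rem}

\subsection{The main theorem}
Fix $c\in\R$ for the rest of the paper, and put
\[
I=\{a\in\C\mid c-2<\re a\leq c\},\qquad S=\{a\in\C\mid\re a\leq c\}.
\]
Thus $I=S\setminus(S-2)$. Let $\Dad(U,K)_I$ be the full triangulated subcategory of admissible complexes $M$ with $\Sigma(M)\subset I$.

\begin{thm}\label{thm:loc}
The functor
\[
\Loc:\Dad(U,K)_I\longrightarrow\Dad(\D^\circ,K)
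\]
is an equivalence. Its inverse sends an admissible $\D^\circ$-module $\mc M$ to $\kappa^{-1}(\mc M^S)$.
\end{thm}

\begin{proof}
No two elements of $I$ differ by an integer $\geq2$, so $\Loc$ is fully faithful by Theorem~\ref{thm:compare}. Its essential image is thus a triangulated subcategory, and it suffices to show that it contains each admissible module $\mc M$. Put $N=\mc M^S$. Since $f$ lowers all entries by $2$, we have $N[f^{-1}]=\mc M$. By Theorems~\ref{thm:koszul} and~\ref{thm:residue}, the following two claims complete the proof.

\smallskip
{\bf Claim 1}: $N$ is finitely generated over $\D$.

Choose a finitely generated $(\D,K)$-submodule $N'\subset\mc M$ with $N'[f^{-1}]=\mc M$. It is admissible, so $\Sigma(N')$ is finite. For large $k$, Proposition~\ref{prop:key}(2) applies to $N'$ and the lower set $S-2k$. It gives $f^kN=\mc M^{S-2k}\subset N'$. As $\D$ is noetherian, $f^kN$ is finitely generated. Since $f\D=\D f$, so is $N$.

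\smallskip
{\bf Claim 2}: $\Sigma(N)\subset I$.

By Lemma~\ref{lem:central}(2), $\Sigma(N)\subset S$. Let $a\in S-2$. The map $\x$ is bijective for $\mc M$, hence injective for $N$. Let $w\in(N\otimes E)_a$ be nonzero, with generalized central character $\psi$. Then $\psi$ arises from a multiset in $S$ by replacing $a$ with $a+1$, so its entries lie in $S$. The element $\x^{-1}w\in(\mc M\otimes E^*)_a$ also has character $\psi$. By Lemma~\ref{lem:central}(2) it lies in $\mc M_\chi\otimes E^*$, where $\chi$ arises from $\psi$ by replacing $a+1$ with $a+2$. Since $a+2\in S$, we get $\x^{-1}w\in N\otimes E^*$. Thus $a\notin\Sigma(N)$.
\end{proof}

\section{Simple modules and category $\mc O$}\label{sec:O}

\subsection{The spectrum of a simple module}
For a nonzero module $N$ whose degrees are bounded above, let $d(N)$ be the largest degree and put $N_{\mathrm{top}}=N_{d(N)}$. If $L$ is a simple admissible $(U,K)$-module, then $L_{\mathrm{top}}=L^{\g_1}$ is a simple $(\g_0,K)$-module and $L=\Lambda(\g_{-1})L_{\mathrm{top}}$. Every simple $(\g_0,K)$-module $W$ is the top of exactly one such $L$, the simple quotient of $U\otimes_{U(\g_0\oplus\g_1)}W$ (cf.~\cite{CM}).

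\begin{prop}\label{prop:spectrum}
For a simple admissible module $L$, the set $\Sigma(L)$ is the set of eigenvalues of $\rho_+$ on $L_{\mathrm{top}}\otimes E$.
\end{prop}

\begin{proof}
Put $W=L_{\mathrm{top}}$ and $d=d(L)$. The part of $L\otimes V$ of degree $d$ is $W\otimes E$, where $y=\rho_+$ by Lemma~\ref{lem:y}(1). So it suffices to show that a generalized eigenspace $\Theta$ of $y$ with $\Theta_d=0$ is zero.

The module $L\otimes V$ is generated by $W\otimes V$ over $\Lambda(\g_{-1})$, and $\Theta$ is a direct summand of it. Hence $\Theta_{d-1}$ generates $\Theta$, and the projection $q:W\otimes E^*\to\Theta_{d-1}$ is onto. By Lemma~\ref{lem:y}(3), $q(\rho_-+2)=yq$.

On the other hand, $\g_1$ kills $\Theta_{d-1}$, and $L_{d-1}\otimes E$ has no nonzero $\g_1$-invariants. So the map $\iota:\Theta_{d-1}\to W\otimes E^*$, $w\mapsto w_-$, is injective. By Lemma~\ref{lem:y}(2), $\iota y=\rho_-\iota$.

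Thus $\varphi=\iota q$ satisfies $\varphi(\rho_-+2)=\rho_-\varphi$. But $Z$ acts on $W$ by scalars, so by \eqref{eq:casimir} every $\g_0$-endomorphism of $W\otimes E^*$ commutes with $\rho_-$. Hence $\varphi=0$, and so $\Theta=0$.
\end{proof}

\subsection{A bijection of simple objects}
Let $K=B$ or $O_n$. Admissible $(U,K)$-modules have finite length, since they have finite length over $(\g_0,K)$. An admissible $(\D^\circ,K)$-module is generated by a finite-dimensional subspace stable under $K$ and $Z$. Its characteristic variety therefore lies in the locus of Lemma~\ref{lem:dim}(3). So it is holonomic, and it too has finite length.

\begin{thm}\label{thm:simples}
Let $K=B$ or $O_n$. The following sets of isomorphism classes are in bijection:
\begin{itemize}
\item[(i)] simple admissible $(U,K)$-modules $L$ with $\Sigma(L)\subset I$;
\item[(ii)] simple admissible $K$-equivariant $D$-modules $\pi$ on $GL_n/O_n$;
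\item[(iii)] simple $(\g_0,K)$-modules $W$ such that all eigenvalues of $\rho_+$ on $W\otimes E$ lie in $I$.
\end{itemize}
The bijections are given by $L_{\mathrm{top}}\cong W\cong(\pi^S)_{\mathrm{top}}$. The module $\pi$ occurs once in $H^\bullet(\Loc L)$, and every other composition factor $\pi'$ has $d(\pi'^S)<d(\pi^S)$.

Moreover, $M\in\Dad(U,K)_I$ has $H^p(M)=0$ for all $p<0$ if and only if, for every $j$, each composition factor $\pi$ of $H^j(\Loc M)$ has $d(\pi^S)\leq j$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:spectrum} matches (i) with (iii). For $M\in\Dad(U,K)_I$, Theorem~\ref{thm:residue} and Proposition~\ref{prop:key} give
\begin{equation}\label{eq:lattice}
H^j(\kappa M)=H^j(\Loc M)^S.
\end{equation}

Let $L$ be as in (i). The complex $\kappa(L)$ vanishes in degrees above $d(L)$, and its part of degree $d(L)$ is the simple module $L_{\mathrm{top}}$. The functor $\mc M\mapsto\mc M^S$ is exact and kills no nonzero admissible $\D^\circ$-module. By \eqref{eq:lattice}, exactly one composition factor $\pi(L)$ of $H^\bullet(\Loc L)$, counted with multiplicity, has $d(\pi(L)^S)=d(L)$, and all others have a smaller value. Moreover $(\pi(L)^S)_{\mathrm{top}}\cong L_{\mathrm{top}}$, so $L\mapsto\pi(L)$ is injective.

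Let $\pi$ be as in (ii). By Theorem~\ref{thm:loc}, its class in the Grothendieck group is a finite sum $\sum c_L[\Loc L]$ over modules in (i). Choose $L$ with $c_L\neq0$ and $d(L)$ maximal. Then $[\pi(L)]$ has coefficient $\pm c_L$ in this sum, so $\pi\cong\pi(L)$.

Finally, every nonzero $\g$-module has nonzero $\g_1$-invariants. So $M$ has no negative cohomology if and only if $H^k(\g_1,M)=0$ for all $k<0$. By \eqref{eq:CE}, this means that each $H^j(\kappa M)$ lies in degrees $\leq j$. The last statement now follows from \eqref{eq:lattice}.
\end{proof}

A $t$-structure is determined by its non-negative part. So the last statement recovers the abelian category of admissible modules with spectrum in $I$ from the $D$-modules and the function $\pi\mapsto d(\pi^S)$. For $K=O_n$, the theorem classifies Ginzburg's simple admissible $D$-modules on $GL_n/O_n$ by the irreducible Harish-Chandra modules of $P(n,\R)$ with spectrum in $I$.

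\subsection{Category $\mc O$ and $GL(n,\R)$}
Let $\mc O$ be the category of admissible $(U,B)$-modules. This is the BGG category of $\mf p(n)$ with weights in $\Z^n$, with a fixed choice of parity. Let $L(\lambda)\in\mc O$ be the simple module whose top is the simple $\g_0$-module $L_0(\lambda)$ of highest weight $\lambda$. Let $\mc H$ be the category of finitely generated $(\mf{gl}(n),O_n)$-modules on which $Z$ acts as it does on the trivial module. These are the Harish-Chandra modules of $GL(n,\R)$ with trivial infinitesimal character.

Recall that a word in the positive integers is a \emph{lattice word} if, for each $k\geq1$, every initial segment contains at least as many letters $k$ as letters $k+1$.

\begin{thm}\label{thm:O}
There is an equivalence
\[
\{M\in D^b(\mc O)\mid\Sigma(M)\subset\{0,-1\}\}\ \simeq\ D^b(\mc H).
\]
The module $L(\lambda)$ lies in the left side if and only if the integers $w_i=i-1-\lambda_i$ are non-negative and the nonzero ones form a lattice word. Theorem~\ref{thm:simples} matches these weights with the simple objects of $\mc H$.
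\end{thm}

\begin{proof}
Take $K=B$ and $c=0$. All entries of central characters are now integers, so $\Sigma(M)\subset\Z$, and $I\cap\Z=\{0,-1\}$. On a $B$-equivariant module, $Z$ acts locally finitely and $z$ acts semisimply. So the admissible modules form a direct summand of $\fmod(R,B)$, and $\Dad(R,B)$ is their bounded derived category.

For $R=\D^\circ$, the admissible modules are the $B$-equivariant coherent $D$-modules on $GL_n/O_n$. Pulling back to $GL_n$ identifies them with the $O_n$-equivariant coherent $D$-modules on $B\backslash GL_n$. By \cite{BB}, global sections identify the latter with $\mc H$. The equivalence now follows from Theorem~\ref{thm:loc}.

The signature rule for $\mf{gl}(n)$ (see \cite[Chapter 4]{BK}) states the following. The number $a$ is an eigenvalue of $\rho_+$ on $L_0(\lambda)\otimes E$ if and only if some initial segment of $(\lambda_1,\lambda_2-1,\dots,\lambda_n-n+1)$ contains more entries $a$ than entries $a+1$. By Proposition~\ref{prop:spectrum}, $\Sigma(L(\lambda))\subset\{0,-1\}$ therefore means that, for each integer $k\neq0,1$, no initial segment of $w$ contains more letters $k$ than letters $k-1$. For $k<0$ these conditions exclude negative letters, and for $k\geq2$ they are the lattice condition.
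\end{proof}

\begin{rem}
The bijection can be checked by counting. Lattice words of length $k$ are equinumerous with involutions in $\mf S_k$. So there are $\sum_{\sigma^2=1}2^{\mathrm{fix}(\sigma)}$ weights in Theorem~\ref{thm:O}, where $\sigma\in\mf S_n$ and $\mathrm{fix}(\sigma)$ is its number of fixed points. This is also the number of irreducible equivariant local systems on the $B$-orbits in $GL_n/O_n$. For $n=2$ the five weights are $(0,1)$, $(0,0)$, $(-1,1)$, $(-1,0)$ and $(-1,-1)$.
\end{rem}

We end by showing that, as the rank varies, these modules determine all irreducible characters in $\mc O$.

\begin{cor}\label{cor:universal}
For every $\lambda\in\Z^n$ there are $m\geq1$ and a simple $\mf p(m+n)$-module $L(\mu)$ with spectrum in $\{0,-1\}$ which has the following property. The highest eigenspace of $h=\diag(m,\dots,2,1,0,\dots,0)$ on $L(\mu)$ is isomorphic over $\mf p(n)$ to $L(\lambda)$ tensored with a one-dimensional module.
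\end{cor}

\begin{proof}
Let $w_i=i-1-\lambda_i$, and choose integers $k,r$ with $1\leq w_i+k\leq r$ for all $i$. Then
\[
1^{rn}\,2^{(r-1)n}\cdots r^{n}\,(w_1+k)\cdots(w_n+k),
\]
where exponents denote repetition, is a lattice word. Let $m+n$ be its length and $\mu$ the corresponding weight, so that $\mu_{m+i}=\lambda_i+m-k$. The eigenvalues of $\operatorname{ad}h$ are non-negative on the positive root vectors and non-positive on the negative ones. Hence the highest eigenspace of $h$ on $L(\mu)$ is the simple module of highest weight $\mu$ over the centralizer $\mf{gl}(1)^m\oplus\mf p(n)$ of $h$. Over $\mf p(n)$ it is $L(\lambda)\otimes\det^{m-k}$, up to parity.
\end{proof}

\appendix
\section{}

\subsection{Proof of Lemma~\ref{lem:y}}\label{app:y}
The operator $u'_\alpha$ maps $E$ to $E^*$ and kills $E^*$, while $l'_\beta$ maps $E^*$ to $E$ and kills $E$. On $E^*$ we have
\[
\sum_\alpha u'_\alpha u_\alpha=-\sum_{s<t}(e_{ss}+e_{tt})-2\sum_se_{ss}=-(n+1),\qquad
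\sum_\beta l_\beta l'_\beta=\sum_{s<t}(e_{ss}+e_{tt})=n-1.
\]
The first sum in \eqref{eq:y} acts as $\rho_+$ on $M\otimes E$ and as $\rho_-+n+1$ on $M\otimes E^*$.

(1) The second and third sums in \eqref{eq:y} kill $M^{\g_1}\otimes E$.

(2) Invariance means that $(u_\alpha\otimes1)w=-(1\otimes u_\alpha)w$. Hence
\[
(u_\alpha\otimes u'_\alpha)w=-(1\otimes u'_\alpha)(u_\alpha\otimes1)w=(1\otimes u'_\alpha u_\alpha)w.
\]
So the second sum contributes $-(n+1)w_-$. The third sum takes values in $M\otimes E$.

(3) The second sum kills $w$. Since $(1\otimes l'_\beta)w\in W\otimes E$, we have
\[
(l_\beta\otimes l'_\beta)w=(l_\beta\otimes1)(1\otimes l'_\beta)w\equiv-(1\otimes l_\beta l'_\beta)w\pmod{\g_{-1}(W\otimes E)}.
\]
So the third sum contributes $-(n-1)w$, and the total is $(\rho_-+2)w$. \qed

\subsection{Proof of Lemma~\ref{lem:dim}}\label{app:dim}
Put $\delta=\dim Y=n(n+1)/2$. Since $\mc X_K$ is nonempty and is defined by $\binom n2$ equations, part (1) amounts to the inequality $\dim\mc X_K\leq\dim\mf k^\perp+n$.

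Let $K=1$. The matrices of corank $k$ form the orbit of $\diag(1^{n-k},0^k)$, which has dimension $\delta-k(k+1)/2$. At this point the equations say that the upper left block of $\eta$ is symmetric and that its lower left block is zero. So the fiber has dimension
\[
(n-k)(n-k+1)/2+nk=\delta+k(k-1)/2.
\]
The corank $k$ part of $\mc X_1$ therefore has dimension $2\delta-k=n^2+n-k$. This proves (1) for $K=1$, as well as (2).

Let $K=B$ or $O_n$. For $\eta\in\g_0$, consider the operator $T_\eta(b)=\eta b-b\eta^t$ on all $n\times n$ matrices. As $\eta^t$ is conjugate to $\eta$, its rank is the dimension of the conjugacy class $\mathbb O$ of $\eta$. It maps symmetric matrices to skew ones and skew matrices to symmetric ones. Its adjoint for the form $\tr(b_1^tb_2)$ is $T_{\eta^t}$, and $T_{g\eta g^{-1}}(gbg^t)=gT_\eta(b)g^t$. Hence its two restrictions have equal rank. So the fiber of $\mc X_K$ over $\eta\in\mf k^\perp$ has dimension $\delta-\frac12\dim\mathbb O$.

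On the other hand, $\dim(\mathbb O\cap\mf k^\perp)\leq\frac12\dim\mathbb O$. This is \cite[Theorem 3.3.7]{CG} for $K=B$, and it is proved in \cite{KR} for $K=O_n$. Only finitely many classes share a characteristic polynomial. So the part of $\mc X_K$ where $\eta$ has a given characteristic polynomial has dimension at most $\delta$, which proves (3).

For $K=B$, every $\eta\in\mf k^\perp$ is nilpotent, so $\dim\mc X_K\leq\delta=\dim\mf k^\perp+n$. For $K=O_n$ we get $\dim\mc X_K\leq\delta+n=\dim\mf k^\perp+n$. This proves (1). \qed

\end{document}
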